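\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\ball}{ball}
\DeclareMathOperator{\gain}{gain}
\newcommand{\eps}{\varepsilon}
\newcommand{\OPT}{\mathsf{OPT}}
\newcommand{\w}{\mathrm{w}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\Solve}{\textsc{Solve}}

\title{Approximating the Min-Cost Bipartite Matching with Penalties\\ in Optimal Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In minimum-cost bipartite matching with penalties, we pair red points with blue points of a metric space. Each pair costs its distance, and each point left alone costs its own penalty. For $n$ points in a space of constant doubling dimension, Oh, Park, and Song recently gave a randomized $(1+\eps)$-approximation in $O(n\poly(\log n,1/\eps))$ time. We give a deterministic $(1+\eps)$-approximation in
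\[
2^{O(\lambda)}\,n\log n+\eps^{-O(\lambda)}\,n
\]
time, where $\lambda$ is the doubling dimension. The spread and the penalties are arbitrary, and the number of pairs may be constrained to any interval. We also prove that both terms are necessary, up to the constants in the exponents, for every randomized algorithm that accesses the metric by distance queries.
\end{abstract}

\section{Introduction}

Two point sets are often compared by pairing their points at small total distance. If the sets differ in size or contain outliers, some points should be allowed to stay unpaired, at a price that reflects their importance. Formally, let $R$ and $B$ be disjoint finite sets in a metric space with distance $d$. Let $X=R\cup B$ and $n=|X|$, and let $p\colon X\to\mathbb R_{\ge0}$ be a penalty function. A \emph{matching} is a set $M\subseteq R\times B$ of disjoint pairs, and its cost is
\[
\w(M)=\sum_{(r,b)\in M}d(r,b)+\sum_{v\text{ unmatched}}p(v).
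\]
The \emph{minimum-cost bipartite matching with penalties} problem is to minimize $\w(M)$. We consider spaces of \emph{doubling dimension} at most $\lambda$, in which each ball of radius $r$ is covered by $2^\lambda$ balls of radius $r/2$.

Oh, Park, and Song~\cite{OPS} obtained the first near-linear time $(1+\eps)$-approximation for this problem. Their algorithm is randomized and takes $O(n\poly(\log n,1/\eps))$ time, where the degree of the polynomial grows with $\lambda$. One can also run a general minimum-cost flow algorithm on a spanner, after rounding the costs. The very recent algorithm of Wice~\cite{Wice} then gives $\eps^{-O(\lambda)}n\log^{O(1)}n$ expected time, and that of van den Brand et al.~\cite{vdB} gives $\eps^{-O(\lambda)}n^{1+o(1)}$ deterministic time.

\paragraph{Our result.}
We remove the randomness and all but one logarithmic factor, and we separate that factor from the dependence on $\eps$. We also allow a constraint on the number of pairs. Throughout, $\lambda\ge1$ is a given integer, and all implicit constants are absolute.

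\begin{theorem}\label{thm:main}
Let $R$ and $B$ be disjoint sets, with $n$ points in total, in a metric space of doubling dimension at most $\lambda$, and let $p$ be a penalty function. Let $0\le k_1\le k_2\le\min\{|R|,|B|\}$ be integers, and let $\OPT$ be the minimum cost of a matching with between $k_1$ and $k_2$ pairs. For $0<\eps\le1/2$, such a matching of cost at most $(1+\eps)\OPT$ can be computed deterministically in $2^{O(\lambda)}n\log n+\eps^{-O(\lambda)}n$ time.
\end{theorem}

The problem of~\cite{OPS} is the case $k_1=0$, $k_2=\min\{|R|,|B|\}$. Taking $p=0$ and $k_1=k_2=k$ gives $k$-partial matching, which includes perfect matching. The running time cannot be improved, apart from the constants in the exponents.

\begin{theorem}\label{thm:lower}
There are constants $\lambda_0,c_0>0$ with the following property. Let $\lambda\ge\lambda_0$ and $0<\eps\le1/4$, and let $n\ge2\eps^{-\lambda}$ be even. Suppose that a randomized algorithm accesses the metric by distance queries and, on every $n$-point instance of doubling dimension at most $\lambda$, outputs a $(1+\eps)$-approximate matching with penalties with probability at least $2/3$. Then it makes $\Omega(2^{c_0\lambda}n\log n+\eps^{-c_0\lambda}n)$ queries in the worst case.
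\end{theorem}

We have not optimized the exponents in either theorem. The lower bound does not apply to Euclidean points given by coordinates.

\paragraph{Additional related work.}
For perfect matching in $\mathbb R^{\mathrm d}$, Raghvendra and Agarwal~\cite{RA} gave a randomized near-linear time approximation scheme, and Agarwal et al.~\cite{ACRX} gave a deterministic one. Fox and Lu~\cite{FL} improved the deterministic bound to $O(n\eps^{-\mathrm d-2}\log^4n\log\log n)$. For polynomial spread, Agarwal et al.~\cite{ARSY} gave a Monte Carlo algorithm with running time $O(n\eps^{-2\mathrm d-5}\log n\,(\log\log n)^{2\mathrm d+5})$. The last two papers also treat weighted points, which we do not. For fixed $\eps$ and dimension, Theorem~\ref{thm:main} improves these bounds even without penalties. For $k$-partial matching in the plane, Agarwal, Chang, and Xiao~\cite{ACX} gave a $(1+\eps)$-approximation in $O((n+k\sqrt k)\operatorname{polylog}(n/\eps))$ time.

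\paragraph{Terminology for flows.}
A \emph{network} is a directed multigraph with real costs $c_e$ and capacities $u_e\in\mathbb Z_{\ge0}\cup\{\infty\}$. A \emph{flow of value $x$ from $a$ to $a'$} is a nonnegative function $f$ on the arcs with net outflow $x$ at $a$, $-x$ at $a'$, and $0$ elsewhere. A \emph{circulation} has net outflow $0$ everywhere. We call $f$ \emph{feasible} if $f\le u$, and write $c(f)=\sum_ec_ef_e$. The minimum cost of a feasible flow is a convex function of its value. For an integer value, one can find an integral optimum, or detect infeasibility or unboundedness, in time polynomial in the size of the graph~\cite{Orlin}.

We work on a real RAM. A distance query, the operation $\lfloor\log_2x\rfloor$, and the usual operations on $O(\log n)$-bit integers each take unit time.

\section{Main Obstacles and Our Approach}

\paragraph{The framework of Oh, Park, and Song.}
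Following~\cite{RA}, the algorithm of~\cite{OPS} augments along paths with $O((n/\eps)\log n)$ edges in total. It finds them in a random hierarchical partition with $\Theta(\log n)$ levels. Every level distorts distances, so every cluster must be described to precision about $\eps/\log n$. Consequently, each path edge costs $(\eps^{-1}\log n)^{O(\lambda)}$ time.

\paragraph{Why transportation algorithms are insufficient.}
The algorithms of~\cite{FL,ARSY} solve an uncapacitated flow problem. One might encode penalties by joining every point $v$ to a new vertex by an edge of length $p(v)$. However, many points could then walk to one point of small penalty and leave through its edge. These edges therefore need capacities. We must improve flows in residual networks, which are directed and have negative costs.

\paragraph{Our approach.}
We cover the arcs of the residual network by overlapping regions of about $K$ arcs each. Each region has a few \emph{portals}, whose number does not depend on $K$. Because of the overlap, every cycle that is not inside one region can be made to change regions only at portals, with detours that are small compared with its length. No random choice is needed.

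We then replace each region by a few arcs between every two of its portals. The arcs for one pair describe the cost of sending flow between them \emph{as if no other pair used the region}. The resulting coarse network is too optimistic, but only by a congestion factor that is essentially independent of $K$. Hence a coarse solution, scaled down, captures a definite fraction of the possible improvement.

For large $K$, the coarse network shrinks by more than the number of times we need to solve it. Recursion thus reduces the optimality gap by a constant factor in linear time. We do this $O(\log n)$ times at constant accuracy, and then $O(\log(1/\eps))$ times at accuracy $\eps$.

Several ingredients have precedents. Portals go back to Arora~\cite{Arora} and, in doubling metrics, to Talwar~\cite{Talwar}. Our regions form a Whitney-type cover and resemble the cells of approximate Voronoi diagrams~\cite{HP}. Axiotis et al.~\cite{AKMSV}, building on Devanur et al.~\cite{DDSSS}, minimize sums of submodular functions by repeatedly replacing each residual summand by arcs between pairs of elements. Our coarse network is an analogue for flow costs. Balancing the number of recursive calls against their size is the principle of recursive preconditioning; see, for example,~\cite{KM}.

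\section{Main Algorithm}

This section describes the algorithm and states the lemmas on which it rests. They are proved in Sections~\ref{sec:analysis}--\ref{sec:spread}.

\paragraph{Reduction to bounded spread.}
Call a metric space \emph{well-packed} if, for all $0<r\le r'$, every subset with pairwise distances in $[r,r']$ has at most $(2r'/r)^{O(\lambda)}$ points. Doubling dimension at most $\lambda$ implies this property. It passes to subsets. It also passes to the product with $\mathbb R$ under the sum of the two distances, as one sees by cutting $\mathbb R$ into intervals of length $r/2$. We take such products only a bounded number of times.

An instance is \emph{normalized} if it is well-packed, distances between distinct points lie in $[1,n^{O(1)}]$, penalties are at most $n^{O(1)}$, and $\OPT\ge n$.

\begin{lemma}\label{lem:normalize}
Let $n\ge2$. In $2^{O(\lambda)}n\log n$ time we can either find an optimal matching or construct a normalized instance with the same $R,B,k_1,k_2$. In the latter case, for $1\le\alpha\le2$, every $\alpha$-approximate solution of the new instance is an $\alpha(1+1/n)$-approximate solution of the original one.
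\end{lemma}

It suffices to achieve the ratio $1+O(\eps)$ when $1/\eps$ is a sufficiently large integer. If $\eps<1/n$, we solve the problem exactly by minimum-cost flow in $n^{O(1)}\le\eps^{-O(1)}$ time. Hence we assume until Section~\ref{sec:spread} that $\eps\ge1/n$ and that the instance is normalized.

\subsection{Flow Network}

We use the standard spanner obtained from a hierarchy of nets; see~\cite{GGN,HM}.

\begin{lemma}\label{lem:spanner}
For $V\subseteq X$ and $0<\xi\le1$, we can construct in $2^{O(\lambda)}|V|\log n+(2/\xi)^{O(\lambda)}|V|$ time a graph $H_\xi(V)$ on $V$ with the following properties.
\begin{enumerate}
\item[(a)] Each edge is owned by one endpoint. A vertex $x$ owns at most $(2/\xi)^{O(\lambda)}$ edges, and their lengths lie in $[r_x,20r_x/\xi]$ for a known $r_x>0$. Decreasing $\xi$ only adds edges.
\item[(b)] Each ordered pair $(x,y)$ has a \emph{route}, which is a walk from $x$ to $y$ of length at most $(1+\xi)d(x,y)$. Given $q$ pairs with integer amounts, the total flow obtained by sending these amounts along their routes can be computed in $(2/\xi)^{O(\lambda)}(q+|V|)$ time.
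\end{enumerate}
\end{lemma}

For $\xi\in\{1/2,\eps\}$, the network $\G_\xi$ has vertex set $X\cup\{s,t\}$. We call $s$ and $t$ the \emph{hubs}. The arcs are as follows.
\begin{itemize}
\item Both orientations of every edge $xy$ of $H_\xi(X)$, with cost $d(x,y)$ and infinite capacity.
\item Separate arcs of the same kind for the edges of $H_1(X)$.
\item Unit-capacity arcs $(s,r)$ of cost $-p(r)$ for $r\in R$, and $(b,t)$ of cost $-p(b)$ for $b\in B$.
\item $k_2-k_1$ parallel unit-capacity arcs $(t,s)$ of cost $0$.
\end{itemize}
A \emph{plan} is an integral feasible flow $f$ of value $k_1$ from $s$ to $t$. It uses the hub arcs of $k$ red and $k$ blue points for some $k\in[k_1,k_2]$. Its weight
\[
\w(f)=c(f)+\sum_{v\in X}p(v)
\]
is the total distance traveled by the flow plus the penalties of the unused points. Path decomposition gives $\w(f)\ge\OPT$. Routing an optimal matching gives a plan of weight at most $(1+\xi)\OPT$.

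\begin{lemma}\label{lem:extract}
From a plan $f$ in $\G_\eps$, we can compute a matching $M$ with $k_1\le|M|\le k_2$ and $\w(M)\le(1+\eps)\w(f)$ in $2^{O(\lambda)}n\log n+\eps^{-O(\lambda)}n$ time.
\end{lemma}

\subsection{Frames and Gain}

All networks at one depth of our recursion have the same graph and differ only in costs and capacities. This lets us do the geometric work once per depth.

\begin{definition}
A \emph{frame} is a loopless directed multigraph on $V\cup\{s,t\}$, where $V\subseteq X$, whose arcs are partitioned into $m\le n^{O(1)}$ \emph{bundles}. Each bundle $z$ has a \emph{center} $x_z\in X$ and a \emph{size} $\ell_z\in[1,n^{O(1)}]$. All non-hub endpoints of its arcs lie in the closed ball $\ball(x_z,\ell_z)$. We write $\ell_e$ for the size of the bundle of $e$. The \emph{width} of the frame is the largest number of arcs in a bundle. For each orientation $(x,y)$ of each edge of $H_1(V)$, the frame has a distinguished \emph{backbone arc} $e=(x,y)$ with $\ell_e=d(x,y)$.

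A \emph{$(\Lambda,U)$-network} on the frame is a choice of costs and capacities such that
\begin{itemize}
\item every backbone arc $(x,y)$ has infinite capacity and cost at most $\Lambda d(x,y)$;
\item every arc of infinite capacity has nonnegative cost;
\item every arc incident to a hub has capacity at most $U$.
\end{itemize}
\end{definition}

Write $\ell(f)=\sum_e\ell_ef_e$. For such a network $\N$ and $\eta\ge0$, define
\[
\gain_\eta(\N)=\max\{-c(g)-\eta\,\ell(g): g\text{ is a feasible circulation in }\N\}.
\]
The maximum is finite and nonnegative, and an integral circulation attains it.

The \emph{doubled frame} $\bar F$ of a frame $F$ has, for each arc $e$, a new reverse arc in the bundle of $e$. For an integral feasible flow $f$ in $\N$, the \emph{residual network} $\N_f$ is defined on $\bar F$. The arc $e$ has cost $c_e$ and capacity $u_e-f_e$, and its reverse has cost $-c_e$ and capacity $f_e$. This is again a $(\Lambda,U)$-network. Adding a feasible circulation $h$ of $\N_f$ to $f$ in the usual way preserves feasibility and changes the cost by $c(h)$. If $g$ is a feasible flow with the same net outflows as $f$, then $g-f$ is represented by a feasible circulation of $\N_f$. Therefore
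\begin{equation}\label{eq:residual}
\gain_\eta(\N_f)\ge c(f)-c(g)-\eta\bigl(\ell(f)+\ell(g)\bigr).
\end{equation}

We view $\G_\xi$ as a $(1,1)$-network on the following frame. The arcs of $H_\xi(X)$ owned by $x$ form a bundle with center $x$ and size $20r_x/\xi$. Each arc of $H_1(X)$ is a backbone arc and forms its own bundle, centered at its tail. Each hub arc forms its own bundle of size $1$, centered at its non-hub endpoint if it has one. This frame has $2^{O(\lambda)}n$ bundles and width $\xi^{-O(\lambda)}$. Since $\w(f)\ge\OPT\ge n$, every plan satisfies
\begin{equation}\label{eq:planlength}
\ell(f)\le(20/\xi)\w(f)+2n\le(21/\xi)\w(f).
\end{equation}

The next lemma is the core of the paper. Its essential feature is that $T$ does not depend on $K$.

\begin{lemma}[Coarsening]\label{lem:coarsen}
For $\Lambda\ge1$ and $0<\eta\le1/2$, there is an integer $T=(\Lambda/\eta)^{O(\lambda)}$ with the following property. Let $F$ be a frame with $m$ bundles and width at most $\omega$, and let $1\le K\le m$ and $U\ge1$ be integers. Put
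\[
U'=TK\omega U,\qquad \omega'=T+\lceil\log_2U'\rceil .
\]
We can construct a frame $F'$ of width at most $\omega'$ with $m'$ bundles, $1\le m'\le T^4m/K$, in time $2^{O(\lambda)}(m+m')\log n+(K\omega\omega')^{O(1)}m$. Afterwards, each of the following operations takes $(K\omega\omega')^{O(1)}m$ time.
\begin{description}
\item[Coarsen.] Given a $(\Lambda,U)$-network $\N$ on $F$, compute a $(2\Lambda,U')$-network $\N'$ on $F'$, with costs $c'$.
\item[Lift.] Given an integral feasible circulation $f'$ in $\N'$ with $-c'(f')\ge\frac12\gain_{\eta/4}(\N')$, compute an integral feasible circulation $h$ in $\N$ with $-c(h)\ge\gain_\eta(\N)/(T^6\omega')$.
\end{description}
\end{lemma}

\subsection{Algorithm}

Fix $\xi\in\{1/2,\eps\}$. For a sufficiently large integer constant $C$, put
\[
P_j=(2^j/\xi)^{C\lambda},\qquad K_j=P_j^{12},\qquad \Lambda_j=4^j,\qquad \eta_j=\frac{\xi^2}{21\cdot8^j}.
\]
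Let $F_0$ be the doubled frame of $\G_\xi$, and let $U_0=1$. Let $m_j$ denote the number of bundles of $F_j$. As long as $m_j\ge K_j$, we apply Lemma~\ref{lem:coarsen} to $\bar F_j$ with
\[
(\Lambda,\eta,K,U)=(2\Lambda_j,\ \eta_j/2,\ K_j,\ U_j),
\]
and set $F_{j+1}=F'$ and $U_{j+1}=U'$.

\paragraph{The recursive procedure.}
The procedure $\Solve_j$ receives a $(\Lambda_j,U_j)$-network $\N$ on $F_j$, with costs $c$.
\begin{enumerate}
\item If $m_j<K_j$, return an integral minimum-cost circulation.
\item Let $\tilde\N$ be $\N$ with costs $\tilde c_e=c_e+\eta_j\ell_e/2$. Set $f=0$.
\item Repeat $P_j^7$ times: coarsen the residual network $\tilde\N_f$, call $\Solve_{j+1}$ on the result, lift its answer, and add the lifted circulation to $f$.
\item Among all circulations $f$ encountered, return one minimizing $c(f)$.
\end{enumerate}
Backbone arcs have $\ell_e=d(x,y)$, so $\tilde\N_f$ is a $(2\Lambda_j,U_j)$-network. Its coarsening is therefore a valid input for $\Solve_{j+1}$.

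\paragraph{The two phases.}
An \emph{improvement step} at accuracy $\xi$ adds $\Solve_0((\G_\xi)_f)$ to the current plan $f$. We start by routing an arbitrary matching with $k_1$ pairs in $\G_{1/2}$, and perform $O(\log n)$ improvement steps at accuracy $1/2$. The result is also a plan in $\G_\eps$. We then perform $O(\log(1/\eps))$ improvement steps at accuracy $\eps$, and apply Lemma~\ref{lem:extract}.

\subsection{Analysis}

The following two lemmas are proved in Section~\ref{sec:analysis}.

\begin{lemma}\label{lem:approx}
The final plan has weight at most $(1+O(\eps))\OPT$.
\end{lemma}

\begin{lemma}\label{lem:time}
At accuracy $\xi$, all frames are constructed in $2^{O(\lambda)}n\log n+\xi^{-O(\lambda)}n$ time, and an improvement step takes $\xi^{-O(\lambda)}n$ time.
\end{lemma}

Thus the first phase takes $2^{O(\lambda)}n\log n$ time and the second takes $2^{O(\lambda)}n\log n+\eps^{-O(\lambda)}n$ time. Together with Lemmas~\ref{lem:normalize} and~\ref{lem:extract}, this proves Theorem~\ref{thm:main}.

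\section{Analysis of the Algorithm}\label{sec:analysis}

We first bound the parameters. Let $T_j$ and $\omega_{j+1}$ be the values of $T$ and $\omega'$ in the application of Lemma~\ref{lem:coarsen} to $\bar F_j$, and let $\omega_0$ be the width of $F_0$.

\begin{lemma}\label{lem:param}
Whenever $m_j\ge K_j$, we have $\omega_{j+1}\le P_j/2$, \ $T_j^6\omega_{j+1}\le P_j^7$, and $m_{j+1}\le m_j/P_j^8$.
\end{lemma}
\begin{proof}
For large $C$ we have $T_j\le P_j/4$ for all $j$, and $2\omega_0\le P_0$. Suppose inductively that the width bound $2\omega_i$ for $\bar F_i$ is at most $P_i$ for all $i\le j$. Then $U_{i+1}\le P_i^{14}U_i$ for these $i$. Since $P_j\ge2^{C(j+1)}$,
\[
\log_2U_{j+1}\le14(j+1)\log_2P_j\le14(\log_2P_j)^2\le P_j/4-1 .
\]
Hence $\omega_{j+1}\le P_j/2$, which continues the induction and gives the second claim. Finally, $m_{j+1}\le T_j^4m_j/P_j^{12}\le m_j/P_j^8$.
\end{proof}

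In particular, the sequence of frames is finite.

\subsection{Correctness and Approximation Bound}

\begin{lemma}\label{lem:solve}
$\Solve_j(\N)$ returns an integral feasible circulation $f$ with $-c(f)\ge\frac12\gain_{\eta_j}(\N)$.
\end{lemma}
\begin{proof}
We use downward induction on $j$. The claim is clear if $m_j<K_j$. Otherwise, let $G=\gain_{\eta_j}(\N)$ be attained by $g$. By~\eqref{eq:residual}, every iterate $f$ satisfies
\[
\gain_{\eta_j/2}(\tilde\N_f)\ge\tilde c(f)-\tilde c(g)-\tfrac{\eta_j}2\bigl(\ell(f)+\ell(g)\bigr)=c(f)+G .
\]
Suppose that $c(f)>-G/2$ for all iterates. By the induction hypothesis and $\eta_{j+1}=(\eta_j/2)/4$, each recursive answer meets the requirement for lifting. Lemmas~\ref{lem:coarsen} and~\ref{lem:param} then show that each round decreases $\tilde c(f)$ by at least $G/(2P_j^7)$. The last iterate has $c(f)\le\tilde c(f)\le-G/2$, a contradiction.
\end{proof}

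\begin{proof}[Proof of Lemma~\ref{lem:approx}]
Let $g$ be a plan in $\G_\xi$ with $\w(g)\le(1+\xi)\OPT$, and put $W_\xi=\frac{(1+\xi)^2}{1-\xi}\OPT$. By~\eqref{eq:residual} and~\eqref{eq:planlength}, every plan $f$ satisfies
\[
\gain_{\eta_0}((\G_\xi)_f)\ge(1-\xi)\w(f)-(1+\xi)\w(g)\ge(1-\xi)\bigl(\w(f)-W_\xi\bigr).
\]
By Lemma~\ref{lem:solve}, an improvement step never increases $\w(f)$, and it multiplies $\max\{0,\w(f)-W_\xi\}$ by at most $3/4$. The initial weight is $n^{O(1)}$ and $W_{1/2}=4.5\,\OPT$, so the first phase reaches weight at most $5\,\OPT$. The second phase then reaches weight at most $W_\eps+\eps\OPT=(1+O(\eps))\OPT$.
\end{proof}

\subsection{Time Complexity}

\begin{proof}[Proof of Lemma~\ref{lem:time}]
There is an integer constant $a$ such that a call of $\Solve_j$ takes at most $P_j^am_j$ time outside its recursive calls. This includes the base case, where the network has $P_j^{O(1)}$ arcs. One improvement step causes $\prod_{i<j}P_i^7$ calls of $\Solve_j$. By Lemma~\ref{lem:param}, its running time is at most
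\begin{equation}\label{eq:sum}
m_0\sum_{j\ge0}\frac{P_j^a}{\prod_{i<j}P_i}.
\end{equation}
We have $P_{j+1}/P_j=2^{C\lambda}\le P_0$. The ratio of term $j+1$ to term $j$ is $2^{aC\lambda}/P_j$, which is at most $1/2$ for $j\ge a$. Each term with $j\le a$ is at most $P_0^{a(a+1)}$. Hence~\eqref{eq:sum} is at most $P_0^{O(1)}m_0=\xi^{-O(\lambda)}n$.

The frame $F_0$ is built by Lemma~\ref{lem:spanner}. The other frames take total time $\sum_j(2^{O(\lambda)}m_j\log n+P_j^{O(1)}m_j)$. The first terms decrease geometrically, and the second terms are bounded as in~\eqref{eq:sum}.
\end{proof}

At the end of Section~\ref{sec:ds}, we check that all flow values have $O(\log n)$ bits. It remains to turn the final plan into a matching. A direct decomposition would cost $\eps^{-O(\lambda)}n\log n$ time, so we sparsify the flow partway through.

\begin{proof}[Proof of Lemma~\ref{lem:extract}]
Delete the hubs and all arcs without flow. For each used point $x$, add a vertex $x^*$ at the same location, with one unit of flow on $(x^*,x)$ if $x$ is red and on $(x,x^*)$ if $x$ is blue. Flow is conserved at all unstarred vertices.

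To \emph{eliminate} an unstarred vertex $x$, repeatedly take arcs $(y,x)$ and $(x,z)$, subtract the smaller of their flows from both, and put this amount on a new arc $(y,z)$. Discard loops and empty arcs, and finally delete $x$. This takes $O(1+\deg x)$ time. It increases neither the number of arcs nor the total distance traveled. Each starred vertex keeps exactly one arc.

We always eliminate an unstarred vertex of minimum degree, found by scanning degree buckets from zero. With $i$ unstarred vertices and at most $q$ arcs, an elimination thus takes $O(1+q/i)$ time.

Choose $\nu=\eps^{-O(\lambda)}$ such that there are initially at most $\nu n$ arcs and $H_\eps(V)$ has at most $\nu|V|$ edges for every $V$. Eliminate vertices until the set $V$ of unstarred vertices has size $\lfloor n/\nu\rfloor$. This takes $O(\nu n\log\nu)$ time. Build $H_\eps(V)$, and replace all arcs between unstarred vertices by their routes. The total distance grows by a factor of at most $1+\eps$, and only $O(n)$ arcs remain. Eliminating the rest of $V$ takes $O(n\log n)$ time. The remaining arcs form a perfect matching between the used red points and the used blue points.
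\end{proof}

\section{Data Structure}\label{sec:ds}

This section proves Lemmas~\ref{lem:spanner} and~\ref{lem:coarsen}.

\subsection{Nets and Routes}

Let $(Z,D)$ be a well-packed metric space with $m$ points whose nonzero distances lie in $[n^{-O(1)},n^{O(1)}]$, and let $\emptyset\ne Q\subseteq Z$. A \emph{net hierarchy} of $Q$ consists of sets $Y_i\subseteq Q$, $i\in\mathbb Z$, with $Y_{i+1}\subseteq Y_i$. Distinct points of $Y_i$ are at least $2^i$ apart, and each point of $Q$ is at distance less than $2^i$ from $Y_i$. We store only a sufficiently wide range of $O(\log n)$ levels. Below it $Y_i=Q$, and above it $Y_i$ is a single point, the root. For $z\in Z$, let
\[
L_i(z)=Y_i\cap\ball(z,3\cdot2^i).
\]
By packing, $|L_i(z)|\le2^{O(\lambda)}$.

The hierarchy and all these lists can be computed from the top down in $2^{O(\lambda)}m\log n$ time. Start with $Y_i=Y_{i+1}$ and scan $Q$, adding each point that is at distance at least $2^i$ from all points chosen so far. File every chosen point under its nearest point in $Y_{i+1}$. Each file has $2^{O(\lambda)}$ entries. All chosen points within $3\cdot2^i$ of $z$ are filed under points of $L_{i+1}(z)$, because $3\cdot2^i+2^{i+1}\le3\cdot2^{i+1}$. So each test and each list takes $2^{O(\lambda)}$ time.

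A point $x\in Y_i\setminus Y_{i+1}$ has \emph{top level} $i$, and its \emph{parent} is its nearest point in $Y_{i+1}$. This defines a tree on $Q$. Let $x^{(i)}$ be the first point of $Y_i$ on the path from $x$ to the root. The path from $x$ to $x^{(i)}$ has length less than $\sum_{j<i}2^{j+1}=2^{i+1}$. We tabulate all points $x^{(i)}$.

\begin{proof}[Proof of Lemma~\ref{lem:spanner}]
Build a net hierarchy of $V$, and put $\gamma=20/\xi$. For $x$ of top level $i$, set $r_x=2^i$ and join $x$ to all other points of $Y_i\cap\ball(x,\gamma2^i)$. The vertex $x$ owns these edges; an edge created twice goes to either endpoint. The level-$i'$ ancestors of these neighbors, for $i'=i+\lceil\log_2\gamma\rceil$, lie in $L_{i'}(x)$. We therefore find the neighbors in $\gamma^{O(\lambda)}$ time by descending from this list. Property (a) follows by packing. The graph contains the tree, and it joins any two points of $Y_i$ at distance at most $\gamma2^i$.

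For $x\ne y$, let $i$ be the least integer with $(\gamma-4)2^i\ge d(x,y)$. Then $d(x^{(i)},y^{(i)})\le d(x,y)+4\cdot2^i\le\gamma2^i$, so these two points are equal or adjacent. The route goes up the tree from $x$ to $x^{(i)}$, across to $y^{(i)}$, and down to $y$. Its length is at most
\[
d(x,y)+8\cdot2^i\le\Bigl(1+\frac{16}{\gamma-4}\Bigr)d(x,y)\le(1+\xi)d(x,y).
\]
To add up many routes, find each middle edge by scanning the edges owned by its endpoints. For the upward parts, record each amount positively at $x$ and negatively at $x^{(i)}$, and take subtree sums. The downward parts are handled in the same way.
\end{proof}

\subsection{Overlapping Regions}

A region may span many distance scales. The next lemma shows that it nevertheless needs portals in only two balls.

\begin{lemma}\label{lem:regions}
There is $\mu=2^{O(\lambda)}$ such that, for $(Z,D)$ as above and an integer $1\le K\le m$, we can compute the following in $2^{O(\lambda)}m\log n$ time: at most $\mu m/K$ subsets of $Z$, called \emph{regions}, and two balls for each region, called its \emph{gates}. Each region has at most $\mu K$ points, and each point lies in at most $\mu$ regions. Moreover, there are a $1$-Lipschitz function $\rho\colon Z\to\mathbb R_{\ge0}$ and a \emph{home region} $A(z)$ for each $z$ such that the balls $S_z=\ball(z,\rho(z)/2)$ satisfy the following.
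\begin{enumerate}
\item[(a)] $S_z\subseteq A(z)$.
\item[(b)] If $A(z)\ne A(w)$, then some gate of $A(z)$ has radius at most $100(D(z,w)+\rho(z))$ and contains $S_z$ or $S_w$.
\end{enumerate}
\end{lemma}
\begin{proof}
\emph{A sample.} Build a net hierarchy of $Z$. A \emph{level-$i$ class} is a set $\{z:z^{(i)}=x\}$. It has diameter less than $2^{i+2}$. The classes form a laminar family, so we can order $Z$ with every class contiguous. Let $Q$ consist of the points in positions $K,2K,\ldots$. Then $1\le|Q|\le m/K$, and a class that avoids $Q$ has fewer than $K$ points. Put $\rho(z)=D(z,Q)$. From now on, $Y_i$ and $L_i$ refer to a net hierarchy of $Q$.

\emph{Cells.} For $z\notin Q$, let $i(z)$ be the least $i$ with $D(z,Y_i)\le2^{i+1}$, and let $q(z)$ be a nearest point of $Y_{i(z)}$. Minimality and the covering property of $Y_{i(z)-1}$ give
\begin{equation}\label{eq:level}
2^{i(z)-1}<\rho(z)\le D(z,q(z))\le2^{i(z)+1}.
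\end{equation}
For $q\in Y_i$, define the \emph{cell}
\[
W(q,i)=\{y\in Z\setminus Q:\ |i(y)-i|\le2,\ D(y,q)\le3\cdot2^i\}.
\]
Each point lies in $2^{O(\lambda)}$ cells, which can be read from its lists.

Each cell has at most $2^{O(\lambda)}K$ points. Indeed, every $y\in W(q,i)$ has $\rho(y)>2^{i-3}$, so its level-$(i-5)$ class avoids $Q$. By packing, only $2^{O(\lambda)}$ such classes meet the cell.

Let $z\notin Q$, $i=i(z)$, and $y\in S_z$. Then $2^{i-2}<\rho(y)\le3\cdot2^i$, so $|i(y)-i|\le2$ by~\eqref{eq:level}. Also $D(y,q(z))\le3\cdot2^i$. Hence
\begin{equation}\label{eq:homecell}
S_z\subseteq W(q(z),i(z)).
\end{equation}

\emph{Regions.} Call a pair $(q,i)$ with $q\in Y_i$ \emph{busy} if $L_i(q)$ contains a point $q'\ne q$. In that case $q$ and $q'$ are not both in $Y_{i+2}$. So one of them, say $x$, has top level $i$ or $i+1$, and $q\in L_i(x)$. Charging $(q,i)$ to $x$ shows that there are at most $2^{O(\lambda)}|Q|$ busy pairs.

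For each $q\in Q$, partition the stored levels $i$ with $q\in Y_i$ into intervals. Each busy level is an interval by itself. Each maximal run of other levels is cut greedily, closing an interval as soon as the sizes of its cells sum to at least $K$. An interval $[a,b]$ gives the region $\bigcup_{i=a}^bW(q,i)$, with gates
\[
\ball(q,6\cdot2^a)\quad\text{and}\quad\ball(q,6\cdot2^b).
\]
For $z\notin Q$, the home region is given by the interval of $q(z)$ that contains $i(z)$. For $q\in Q$, we add the home region $\{q\}$, with both gates equal to $\ball(q,0)$.

The sizes of all cells sum to at most $2^{O(\lambda)}m$, and there are at most $2^{O(\lambda)}|Q|$ busy levels and runs. The bounds on the number, size, and overlap of the regions follow, as does the running time. Property (a) follows from~\eqref{eq:homecell}.

\emph{Property (b).} This is trivial for $z\in Q$. Otherwise, let $A(z)$ be given by $q=q(z)$ and $[a,b]$, and put $\delta=D(w,q)$. Then $\rho(w)\le\delta$, and $\delta\le D(z,w)+4\rho(z)$ by~\eqref{eq:level}.

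If $\delta\ge2^{b-2}$, the outer gate has radius at most $24\delta$ and contains $A(z)\supseteq S_z$. If $\delta\le2^{a+2}$, the inner gate contains $S_w$ and has radius at most $6\cdot2^{i(z)}<12\rho(z)$. Both cases give (b).

Suppose finally that $2^{a+2}<\delta<2^{b-2}$. We show that $A(w)=A(z)$. Since $a<b$, no level of $[a,b]$ is busy for $q$. It follows that
\begin{equation}\label{eq:empty}
\text{no $x\in Q$ satisfies }2^a\le D(x,q)<2^{b+1}.
\end{equation}
Indeed, if $2^i\le D(x,q)<2^{i+1}$ with $i\in[a,b]$, then the point of $Y_i$ nearest to $x$ differs from $q$ and lies in $L_i(q)$.

By~\eqref{eq:empty}, $\rho(w)\ge\min\{\delta-2^a,\,2^{b+1}-\delta\}>3\cdot2^a$. Thus $w\notin Q$, and~\eqref{eq:level} gives $a<i(w)<b$. It also gives $D(q(w),q)<4\rho(w)+\delta\le5\delta<2^{b+1}$. By~\eqref{eq:empty} again, $D(q(w),q)<2^a<2^{i(w)}$. Both points lie in $Y_{i(w)}$, so they coincide. Hence $A(w)=A(z)$.
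\end{proof}

\subsection{Portals}

We now take the setting of Lemma~\ref{lem:coarsen}. Number the bundles of $F$ by $Z=\{1,\ldots,m\}$, and define
\[
D(z,z')=d(x_z,x_{z'})+|\ell_z-\ell_{z'}|+|z-z'|/m .
\]
This space is a subset of $X\times\mathbb R\times\mathbb R$, so it is well-packed. Its nonzero distances lie in $[1/m,n^{O(1)}]$. Sizes are at least $1$. Therefore, if arcs of bundles $z$ and $z'$ share a non-hub vertex, then
\begin{equation}\label{eq:adjacent}
D(z,z')\le2(\ell_z+\ell_{z'}).
\end{equation}

Apply Lemma~\ref{lem:regions} to $Z$ and $K$. For a region $A$, let $E_A$ be the set of arcs in its bundles, and let $V_A$ be the set of their non-hub endpoints. Let $0<\theta\le1/2$ be a parameter, fixed below.

For each gate $\ball(q,r)$ of $A$, put $\hat r=r+\ell_q$. Greedily choose a maximal subset of $V_A\cap\ball(x_q,\hat r)$ with pairwise distances at least $\theta\hat r$. The points chosen for the two gates are the \emph{portals} $\Pi_A$ of $A$. By packing, $|\Pi_A|\le\theta^{-O(\lambda)}$.

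Suppose that $v\in V_A$ is an endpoint of an arc $e$ whose bundle $z$ lies in the gate $\ball(q,r)$. The arc $e$ need not belong to $E_A$. Then $d(v,x_q)\le\ell_z+d(x_z,x_q)\le\ell_q+D(z,q)\le\hat r$, and $\ell_q\le\ell_e+r$. Hence
\begin{equation}\label{eq:portal}
d(v,\Pi_A)\le\theta(2r+\ell_e).
\end{equation}

\begin{lemma}\label{lem:cut}
There is a constant $C_0\ge1$ such that every simple directed cycle $\mathcal C$ of $F$ satisfies one of the following.
\begin{enumerate}
\item[(i)] $\mathcal C\subseteq E_A$ for some region $A$.
\item[(ii)] $\mathcal C$ can be cut into paths, called \emph{blocks}, with no hub in their interiors. Each block is assigned to a region $A$ such that $E_A$ contains it. The sum of $d(v,\Pi_A)$ over all blocks and their non-hub ends $v$ is at most $C_0\theta\,\ell(\mathcal C)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Assume that (i) fails. Cut $\mathcal C$ at its hubs, or at one arbitrary vertex if it has no hub. Consider one of the resulting walks $\mathcal W$.

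Split $\mathcal W$ greedily into \emph{pieces}. A piece whose first arc has bundle $z$ continues as long as the bundles of its arcs stay in $S_z$. We assign it to $A(z)$, which contains it by Lemma~\ref{lem:regions}(a). Let $z_1,\ldots,z_\nu$ be the first bundles of the pieces, and put $D_i=D(z_i,z_{i+1})$ for $i<\nu$. By~\eqref{eq:adjacent}, $\sum_{i<\nu}D_i\le4\ell(\mathcal W)$. Since $D_i>\rho(z_i)/2$ and $\rho$ is $1$-Lipschitz,
\begin{equation}\label{eq:junction}
D(z_i,z_{i+1})\le D_i,\qquad\rho(z_i)\le3D_i,\qquad\rho(z_{i+1})\le3D_i.
\end{equation}
If $\mathcal C$ has no hub, then $\nu\ge2$, and the last piece is followed by the first. In this case put $z_{\nu+1}=z_1$ and $D_\nu=\sum_{i<\nu}D_i$. Then~\eqref{eq:junction} also holds for $i=\nu$. In either case, $\sum_iD_i\le8\ell(\mathcal W)$.

Form the blocks by merging consecutive pieces that are assigned to the same region. Consider a remaining junction $v$, between the last arc $e$ of piece $i$ and the first arc $e'$ of the next piece. Their bundles lie in $S_{z_i}$ and $S_{z_{i+1}}$, respectively. Let $A$ be either of the two regions; in both cases $v\in V_A$. By Lemma~\ref{lem:regions}(b) and~\eqref{eq:junction}, some gate of $A$ of radius at most $400D_i$ contains the bundle of $e$ or that of $e'$. So~\eqref{eq:portal} gives
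\[
d(v,\Pi_A)\le\theta(800D_i+\ell_e+\ell_{e'}).
\]
Summing over the junctions gives $O(\theta\,\ell(\mathcal W))$, and summing over the walks proves (ii).
\end{proof}

\subsection{Coarse Network}

Set $\theta=\eta/(36C_0\Lambda)$. The \emph{terminals} of a region are its portals and the two hubs. Choose an integer $T=(\Lambda/\eta)^{O(\lambda)}$ that is at least each of the following: $\mu$, $6\Lambda/\theta+1$, the number of terminals of any region, and twice the number of edges owned by any vertex of a graph $H_1(\cdot)$.

\paragraph{The frame $F'$.}
Let $V'$ be the set of all portals. For each region $A$ and each ordered pair $(a,a')$ of distinct terminals of $A$, create a \emph{summary bundle} of parallel arcs from $a$ to $a'$.
\begin{itemize}
\item If both terminals are portals, the bundle has center $a$ and size $d(a,a')$. It has one arc for each integer $i$ with $|i|\le3\Lambda/\theta$.
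\item Otherwise, the bundle has size $1$ and is centered at its portal, or anywhere if both terminals are hubs. It has one arc for each integer $0\le i\le\log_2U'$.
\end{itemize}
Add the backbone arcs of $H_1(V')$, each as its own bundle. There are between $1$ and $Tm/K$ regions, and each accounts for at least one and at most $2T^2$ bundles. So $1\le m'\le T^4m/K$, and the width is at most $\omega'$. The construction time is as claimed in Lemma~\ref{lem:coarsen}. We write $\ell'$ for sizes in $F'$.

\paragraph{The Coarsen operation.}
Let $\N$ be a $(\Lambda,U)$-network on $F$. The \emph{local network} $\N_A$ has vertex set $V_A\cup\{s,t\}$ and contains the arcs $E_A$ with their costs and capacities. In addition, for all distinct $x,y\in V_A$, it has a \emph{virtual arc} $(x,y)$ of infinite capacity and cost $2\Lambda d(x,y)$. Arcs of infinite capacity have nonnegative costs, so the costs of all feasible flows in $\N_A$ have a common lower bound.

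Let $-\Gamma_A\le0$ be the minimum cost of a feasible circulation in $\N_A$, and let $\Gamma=\sum_A\Gamma_A$. For the summary bundle of $(A,a,a')$, define
\[
\psi(x)=\Gamma_A+\min\{\text{cost of a feasible flow of value $x$ from $a$ to $a'$ in }\N_A\},\qquad x\ge0 .
\]
This function is convex, possibly infinite, and bounded below, and $\psi(0)=0$. The network $\N'$ is defined as follows.
\begin{itemize}
\item If $a$ and $a'$ are portals, arc $i$ has cost $\sigma=i\theta d(a,a')$. Its capacity is an integer $x\ge0$ minimizing $\psi(x)-\sigma x$, or $\infty$ if this function is unbounded below. We find it by a minimum-cost circulation in $\N_A$ with an extra arc $(a',a)$ of cost $-\sigma$ and infinite capacity.
\item Otherwise, arc $i$ has capacity $2^i$ and cost $\psi(2^i)/2^i$. If $\psi(2^i)=\infty$, it has capacity and cost $0$ instead.
\item A backbone arc $(x,y)$ has infinite capacity and cost $2\Lambda d(x,y)$.
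\end{itemize}
Since $\psi$ is bounded below, a summary arc of infinite capacity has positive cost. Thus $\N'$ is a $(2\Lambda,U')$-network. Computing it takes $O(T^2\omega')$ minimum-cost flow computations per region, each on $O((TK\omega)^2)$ arcs. The total time is $(K\omega\omega')^{O(1)}m$.

\begin{lemma}\label{lem:summary}
Consider a summary bundle $z$ with function $\psi$.
\begin{enumerate}
\item[(a)] If one of its arcs has cost $\sigma$ and capacity $u$, then $\psi(x)\le\sigma x$ for all finite $x\in[0,u]$.
\item[(b)] If $x\ge0$ is an integer with $\psi(x)<\infty$, then $x$ units can be distributed over its arcs at total cost at most $\psi(x)+\theta\ell'_zx$, so that no arc receives more than twice its capacity.
\end{enumerate}
\end{lemma}
\begin{proof}
The function $\psi(x)-\sigma x$ is convex and vanishes at $0$. By construction, it is nonpositive at $u$ if $u$ is finite, and unbounded below otherwise. This proves (a).

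For (b), we may assume $x\ge1$. Suppose first that one terminal is a hub. The arcs of $\N_A$ at this hub have total capacity at most $|E_A|U\le U'$, so $x\le U'$. Put all $x$ units on the arc $i$ with $2^i\le x<2^{i+1}$. By convexity, their cost is $x\psi(2^i)/2^i\le\psi(x)$.

Now suppose that both terminals are portals, and put $\delta=d(a,a')=\ell'_z$. The virtual arcs $(a,a')$ and $(a',a)$ show that every increment $\psi(y)-\psi(y-1)$ lies in $[-2\Lambda\delta,2\Lambda\delta]$. For $y=1,\ldots,x$, put unit $y$ on the cheapest arc whose cost $\sigma$ strictly exceeds $\psi(y)-\psi(y-1)$. Such an arc exists, and the excess is at most $\theta\delta$. This gives the cost bound. By convexity, $\psi(y')-\sigma y'$ strictly decreases along $y'=0,1,\ldots,y$, so the arc has capacity at least $y$. An arc of capacity $u$ therefore receives only units with index at most $u$.
\end{proof}

We next show that every improvement available in $\N$ is visible either inside the regions or in $\N'$.

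\begin{lemma}\label{lem:complete}
$\gain_\eta(\N)\le2\gain_{\eta/4}(\N')+T^2\Gamma$.
\end{lemma}
\begin{proof}
Let $g$ be an integral circulation attaining $\gain_\eta(\N)$. Decompose it into simple cycles carrying one unit each, and apply Lemma~\ref{lem:cut} to each cycle. Assign every cycle of type (i) to one region containing it. Extend every block, at each non-hub end, by a virtual arc from or to a nearest portal of its region, unless that end is already such a portal. Each block becomes a walk in $\N_A$ between terminals. The total length $\Delta$ of the added arcs is at most $C_0\theta\,\ell(g)$.

In each region $A$, group the extended blocks by their ordered pair of terminals. Put all closed walks, including the cycles of type (i), into one group. There are at most $T^2$ groups per region. Each group is a feasible flow in $\N_A$, because on $E_A$ it is bounded by $g$. The closed group costs at least $-\Gamma_A$. The group of a summary bundle $z$, consisting of $n_z$ walks, costs at least $\psi_z(n_z)-\Gamma_A$. Summing over all groups gives
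\begin{equation}\label{eq:groups}
\sum_z\psi_z(n_z)\le c(g)+2\Lambda\Delta+T^2\Gamma .
\end{equation}

We construct a circulation $g'$ in $\N'$. Distribute $n_z$ units over each summary bundle $z$ by Lemma~\ref{lem:summary}(b). At each non-hub junction, send one unit from the final portal of one block to the initial portal of the next, along their route in $H_1(V')$. Every cycle of type (ii) thereby becomes a closed walk, so $g'$ is a circulation. Moreover, $g'/2$ is feasible. The routes have total length at most $2\Delta$ and total cost at most $4\Lambda\Delta$.

An arc $e$ with non-hub endpoints has length at most $2\ell_e$. Hence the summary bundle of a block $\beta$ has size at most $2\ell(\beta)$ plus the lengths of the two extensions. This also holds when $\beta$ has a hub end, since the size is then $1$. Therefore
\[
\ell'(g')\le2\ell(g)+3\Delta\le3\ell(g).
\]
By Lemma~\ref{lem:summary}(b) and~\eqref{eq:groups},
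\begin{align*}
c'(g')+\tfrac\eta4\ell'(g')
&\le c(g)+6\Lambda\Delta+T^2\Gamma+\bigl(\theta+\tfrac\eta4\bigr)\ell'(g')\\
&\le c(g)+\bigl(9C_0\Lambda\theta+\tfrac{3\eta}4\bigr)\ell(g)+T^2\Gamma
\;=\;-\gain_\eta(\N)+T^2\Gamma .
\end{align*}
Since $g'/2$ is feasible, the left side is at least $-2\gain_{\eta/4}(\N')$.
\end{proof}

\paragraph{The Lift operation.}
Let $f'$ be an integral feasible circulation in $\N'$. For every summary arc, of cost $\sigma$ and carrying $x$ units, compute an integral minimum-cost flow of value $x$ between its terminals in its local network. By Lemma~\ref{lem:summary}(a), this flow exists and costs at most $\psi(x)\le\sigma x$.

Add together these flows, the backbone part of $f'$, and an integral minimum-cost circulation of every $\N_A$. Then replace every virtual arc and every coarse backbone arc $(x,y)$ by its route in the backbone of $F$. That route costs at most $2\Lambda d(x,y)$, so the cost does not increase. We obtain an integral circulation $h_0$ on $F$ with
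\[
c(h_0)\le c'(f')-\Gamma .
\]
An arc of finite capacity lies in at most $T$ regions, and each region contributes at most $T^2\omega'$ feasible flows. Thus $h_0\le2^\kappa u$, where $2^\kappa$ is the least power of two with $2^\kappa\ge T^3\omega'$.

We scale down by the bitwise rounding of Cohen~\cite{Cohen}. Suppose that an integral circulation is bounded by $2^iu$, with $i\ge1$. Its arcs of odd flow form an undirected multigraph with even degrees, which we decompose into closed trails. Push one unit around each trail in a direction of nonpositive cost. All values become even and stay in $[0,2^iu_e]$, so we can halve them. After $\kappa$ such linear-time passes, we have an integral feasible circulation $h$ with
\begin{equation}\label{eq:lift}
-c(h)\ge2^{-\kappa}\bigl(\Gamma-c'(f')\bigr).
\end{equation}
By Lemma~\ref{lem:spanner}(b), the whole operation takes $(K\omega\omega')^{O(1)}m$ time.

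If $-c'(f')\ge\frac12\gain_{\eta/4}(\N')$, then Lemma~\ref{lem:complete} and $T\ge2$ give $\gain_\eta(\N)\le T^2(\Gamma-c'(f'))$. Since $2^\kappa\le2T^3\omega'$, we conclude that $-c(h)\ge\gain_\eta(\N)/(T^6\omega')$. This completes the proof of Lemma~\ref{lem:coarsen}.\qed

\paragraph{Size of the integers.}
We choose every exact optimum so that its support has no cycle consisting of arcs of infinite capacity. Its entries are then bounded by the prescribed flow value plus the sum of the finite capacities.

In the input of $\Solve_0$, both $\gain_0$ and the finite capacities are at most the weight of the current plan, which is $n^{O(1)}$. Consider a call at depth $j$ whose input has $\gain_0=G$. Its iterates satisfy $\tilde c(f)\le0$. Hence $f_e\le\ell(f)\le2G/\eta_j$, and the residual networks have $\gain_0\le G$. By~\eqref{eq:lift}, the coarse networks have $\gain_0\le P_j^7G$. Coarsening multiplies the bound on finite capacities by at most $P_j^{O(1)}$. By Lemma~\ref{lem:param}, the product of the $P_j$ over all depths except the last is at most $m_0$. Thus all flow values and finite capacities are $n^{O(1)}$.

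\section{Reduction to Bounded Spread}\label{sec:spread}

We prove Lemma~\ref{lem:normalize}. As in~\cite{OPS}, we first estimate $\OPT$ within a polynomial factor, and then discard the irrelevant scales. Our version is deterministic and respects the cardinality constraint. We use the result of Gottlieb and Roditty~\cite{GR} that a $2$-spanner of $X$ with $2^{O(\lambda)}n$ edges can be built deterministically in $2^{O(\lambda)}n\log n$ time.

\subsection{Estimating the Optimal Cost}

For $\tau\ge0$, the \emph{$\tau$-components} are the connected components formed by the spanner edges of length at most $\tau$. Call $\tau$ \emph{sufficient} if some matching with between $k_1$ and $k_2$ pairs has every pair inside a $\tau$-component and leaves only points of penalty at most $\tau$ unmatched.

Consider a component with $r$ red and $b$ blue points, of which $r'$ and $b'$ have penalty greater than $\tau$. The possible numbers of pairs in it are the integers in $[\max\{r',b'\},\min\{r,b\}]$. So $\tau$ is sufficient exactly when all these intervals are nonempty and their sum meets $[k_1,k_2]$. This can be tested in $2^{O(\lambda)}n$ time.

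Sufficiency is monotone, and the least sufficient $\tau$ is $0$, an edge length, or a penalty. We find it by sorting and binary search. An optimal matching shows that $2\,\OPT$ is sufficient. Conversely, a $\tau$-component has diameter at most $n\tau$. Hence
\[
\tau/2\le\OPT\le n^2\tau .
\]
If $\tau=0$, the empty matching is allowed and optimal. Otherwise, scale distances and penalties so that $\tau=2n^3$. Then $n^3\le\OPT\le W$, where $W=2n^5$.

\subsection{Modifying the Metric}

Number the $2W$-components consecutively, and let $\chi(x)$ be the number of the component of $x$. Each component has diameter at most $L=2nW$, and $L\ge4W$. Define the metric
\[
d_1(x,y)=\begin{cases}d(x,y)&\text{if }\chi(x)=\chi(y),\\ L\,|\chi(x)-\chi(y)|&\text{otherwise.}\end{cases}
\]
It is well-packed. To see this, take a set with pairwise distances in $[r,r']$. If $r'<L$, the set lies in one component. If $r>L$, it is isometric to a subset of the line. Otherwise, it meets at most $2r'/L$ components, each in at most $(2L/r)^{O(\lambda)}$ points.

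Write $X=\{x_1,\ldots,x_n\}$. The new instance has
\[
\hat d(x_i,x_j)=d_1(x_i,x_j)+|i-j|,\qquad\hat p(x)=\min\{p(x),4W\}.
\]
It is well-packed, and its distances and penalties lie in the required ranges. Let $\hat\w$ be its cost function.

Every pair of an optimal original matching $M^*$ lies inside one component. Thus
\[
\hat\w(M^*)\le\OPT+n^2\le(1+1/n)\OPT .
\]
A matching $M$ with $\hat\w(M)<4W$ uses no pair between components and pays no truncated penalty, so $\w(M)\le\hat\w(M)$. For $\alpha\le2$, an $\alpha$-approximate solution $M$ of the new instance has $\hat\w(M)\le\alpha(1+1/n)\OPT\le3W$. Therefore $\w(M)\le\alpha(1+1/n)\OPT$. The case $\alpha=1$ also shows that the new optimum is at least $\OPT\ge n$. This proves Lemma~\ref{lem:normalize}.\qed

\section{Lower Bounds}

We prove Theorem~\ref{thm:lower} with one family of instances for each term. Hidden pairs of nearby points have been used for query lower bounds in doubling metrics before, for nearest neighbors~\cite{HM} and for minimum spanning trees~\cite{HHSY}.

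Both families have $N=n/2$ points of each color and optimum at most $N$. All penalties are $2n$, so only perfect matchings are acceptable outputs. Suppose that the algorithm makes at most $q$ queries. For each family, fix the random bits so that it succeeds on at least $2/3$ of the instances.

We use two elementary facts. First, $\frac23k!\ge(k/e)^k$ for $k\ge1$. Second, consider a yes/no decision tree with at most $y$ positive and $q$ negative answers on each path. By Pascal's rule, its number of leaves is at most
\begin{equation}\label{eq:leaves}
\binom{q+y}{y}\le\bigl(e(1+q/y)\bigr)^y .
\end{equation}
The \emph{prefix distance} of two different strings of equal length is $2^{-i}$, where $i$ is the length of their longest common prefix.

\paragraph{The first term.}
Let $a=2^\lambda\le N$ and $h=\lceil\log_aN\rceil$, so that $N^{1/h}\ge\sqrt a$. Give the red points fixed distinct labels in $\{1,\ldots,a\}^h$. Give the blue points the same labels in any of the $N!$ orders. Points with different labels are at their prefix distance, and the two points with the same label are at distance $2^{-h}/N$.

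This is an ultrametric. Each ball with more than two points splits by the next symbol into at most $a$ sets of at most half its diameter. So the doubling dimension is at most $\lambda$. Matching equal labels costs $2^{-h}$, and every other matching costs at least twice as much. The algorithm must therefore have at least $\frac23N!$ different outputs.

Simulate a query $(x,y)$ by asking, for $i=1,\ldots,h$, whether the labels agree in their first $i$ symbols, stopping at the first negative answer. Skip a question if earlier positive answers for the same $i$ already connect $x$ and $y$. For each $i$, the positive answers form a forest. So there are at most $nh$ positive and $q$ negative answers. By~\eqref{eq:leaves},
\[
\bigl(e(1+q/(nh))\bigr)^{2Nh}\ge(N/e)^N .
\]
Hence $q\ge nh\,(a^{1/4}e^{-3/2}-1)$. Since $h\ge(\log_2N)/\lambda$, this is $\Omega(2^{\lambda/8}n\log n)$ for $\lambda\ge\lambda_0$.

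\paragraph{The second term.}
Let $a=2^{\lambda-3}$, $h=\lfloor\log_2(1/\eps)\rfloor-1$, and $k=a^h$. Then $\eps^{-(\lambda-3)/3}\le k\le N$. A \emph{group} has $k$ red and $k$ blue points. Each color is a copy of $\{1,\ldots,a\}^h$ under the prefix distance, whose nonzero values lie in $[4\eps,1]$. The group has a hidden bijection between its colors. Hidden pairs are at distance $1$, and its other red--blue pairs are at distance $1+4\eps$.

Take $\lfloor N/k\rfloor$ groups with arbitrary hidden bijections. They contain $N'\ge N/2$ red points. Any remaining points form a partial group, consisting of fixed hidden pairs. Points in groups $i\ne j$ are at distance $2|i-j|$. These distances satisfy the triangle inequality.

A ball of radius $r<1$ is monochromatic and is covered by $a$ balls of radius $r/2$. For $1\le r<4$, it meets at most three groups and is covered by $6a$ balls of radius $1/2$. For $r\ge4$, three balls of radius $r/2$ suffice. So the doubling dimension is at most $\lambda$.

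The optimum is $N$, so an acceptable matching has at most $N/4\le N'/2$ pairs that are not hidden pairs. A fixed output is therefore acceptable for at most $2^{N'}k^{N'/2}$ instances: choose which red points of the full groups are wrongly matched, and then their hidden partners. The algorithm succeeds on at least $\frac23(k!)^{N'/k}\ge(k/e)^{N'}$ instances.

The only informative queries ask whether a red--blue pair in a full group is hidden. We may assume that no query is repeated, so at most $N'$ answers are positive. By~\eqref{eq:leaves},
\[
e(1+q/N')\cdot2\sqrt k\ge k/e .
\]
Hence $q\ge N'(\sqrt k/(2e^2)-1)=\Omega(\eps^{-\lambda/8}n)$ for $\lambda\ge\lambda_0$. The larger of the two lower bounds is at least half their sum, which proves Theorem~\ref{thm:lower} with $c_0=1/8$.\qed

\end{document}
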